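\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
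\newcommand{\conn}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{Optimal mixing of Potts Glauber dynamics throughout uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Glauber dynamics of the ferromagnetic $q$-state Potts model is conjectured to mix rapidly on every graph of maximum degree $\Delta$ below the tree uniqueness threshold $\beta_u(q,\TT_\Delta)$. We prove a log-Sobolev constant of order $1/n$, and hence the optimal mixing time $\Theta(n\log n)$, in the following settings on $n$ vertices.
\begin{enumerate}
\item[(1)] Random $\Delta$-regular graphs, and all graphs of maximum degree $\Delta$ and sufficiently large constant girth, for every $q\ge2$ and every $\beta<\beta_u(q,\TT_\Delta)$.
\item[(2)] \emph{All} graphs of maximum degree $\Delta$, for every $\beta<\beta_u(q,\TT_\Delta)$ once $q$ exceeds an absolute constant, and for every $\beta<\beta_u(q,\TT_{\Delta+1})$ when $q\ge2$ is arbitrary.
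\item[(3)] Tori and all finite subgraphs of $\ZZ^d$, for every $q\ge2$ and every $\beta<\beta_c(q,\ZZ^d)$.
\end{enumerate}
The first result removes the polylogarithmic loss in a theorem of Blanca, Gheissari, Park and Zhang. The second proves the conjecture for all but finitely many $q$, simultaneously for all degrees. All three follow from one criterion, which involves only connection probabilities in the random-cluster model.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a simple graph on $n\ge2$ vertices, let $q\ge2$ be an integer, and let $\beta>0$. The ferromagnetic Potts model gives a coloring $\sigma\in[q]^V$ the probability
\[
 \mu(\sigma)\propto\exp\Big(\beta\sum_{xy\in E}\one\{\sigma_x=\sigma_y\}\Big).
\]
One step of its Glauber dynamics picks a uniformly random vertex $v$ and redraws $\sigma_v$ from $\mu(\cdot\mid\sigma_{-v})$. The mixing time $t_{\rm mix}$ is the number of steps needed, from the worst initial state, to come within total variation distance $1/4$ of $\mu$.

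On graphs of maximum degree $\Delta\ge3$, the behavior of this chain is expected to be governed by the uniqueness threshold of the infinite $\Delta$-regular tree~\cite{Hag96},
\begin{equation}\label{eq:betau}
 \beta_u(q,\TT_\Delta)=\log\Big(1+\inf_{x>1}\frac{(x-1)(x^{\Delta-1}+q-1)}{x^{\Delta-1}-x}\Big).
\end{equation}
The conjecture, discussed in~\cite{BGPZ}, is that mixing is rapid on every such graph when $\beta<\beta_u(q,\TT_\Delta)$. The threshold cannot be raised, since above it the chain is exponentially slow on random $\Delta$-regular graphs~\cite{CGGRSV,MS13}. Mossel and Sly~\cite{MS13} proved the conjecture for $q=2$. For $q\ge3$ the chain is not monotone, and spectral independence can fail inside the uniqueness regime~\cite[Remark~1.4]{BGPZ}.

Blanca, Gheissari, Park and Zhang~\cite{BGPZ} recently overcame these obstacles on random $\Delta$-regular graphs, where they proved $t_{\rm mix}=O(n(\log n)^\kappa)$ for all $\beta<\beta_u(q,\TT_\Delta)$, with $\kappa=\kappa(q,\Delta,\beta)$. The general lower bound on bounded-degree graphs is $\Omega(n\log n)$~\cite{HS07}. We close this gap. Say that the dynamics \emph{mixes optimally with constant $C$} if $t_{\rm mix}\le Cn\log n$ and the log-Sobolev inequality
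\begin{equation}\label{eq:lsi}
 \Ent_\mu(g^2)\le C\sum_{v\in V}\E_\mu\big[\Var_\mu(g\mid\sigma_{-v})\big]
\end{equation}
holds for all $g:[q]^V\to\mathbb R$. Here $\Ent_\mu f=\E_\mu[f\log f]-\E_\mu f\log\E_\mu f$.

\begin{theorem}\label{thm:treelike}
Fix $\Delta\ge3$, $q\ge2$ and $0<\beta<\beta_u(q,\TT_\Delta)$. There are constants $R_0$ and $C$ such that the Glauber dynamics mixes optimally with constant $C$ on every graph of maximum degree at most $\Delta$ in which each ball of radius $R_0$ contains at most one cycle. This includes all such graphs of girth greater than $2R_0+1$ and, with probability $1-o(1)$, a uniformly random $\Delta$-regular graph.
\end{theorem}

For arbitrary graphs of maximum degree $\Delta$, rapid mixing was known when $q>c(\Delta,\eta)e^{\beta(\Delta-1+\eta)}$ for some $\eta>0$~\cite{BGP16}, and when $\beta<\max\{\frac2\Delta,\frac1\Delta\log\frac{q-1}\Delta\}$~\cite{BCCPSV}. To our knowledge the conjecture was open for every pair $(q,\Delta)$ with $q\ge3$. To state our second result, let
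\begin{equation}\label{eq:betastar}
 \beta_*(q,\Delta)=\sup\big\{\beta>0:\ (\Delta-s)(e^{\beta s}-1)<s(e^\beta+q-1)\ \text{ for }s=1,\dots,\Delta-1\big\}.
\end{equation}

\begin{theorem}\label{thm:general}
There is an absolute constant $q_0$ with the following property. Let $\Delta\ge3$, and suppose that either
\begin{enumerate}[(i)]
\item $q\ge q_0$ and $0<\beta<\beta_u(q,\TT_\Delta)$, or
\item $q\ge2$ and $0<\beta<\beta_*(q,\Delta)$.
\end{enumerate}
Then the Glauber dynamics mixes optimally, with a constant $C(q,\Delta,\beta)$, on every graph of maximum degree at most $\Delta$. Moreover,
\begin{equation}\label{eq:compare}
 \beta_*(q,\Delta)\ge\max\big\{\beta_u(q,\TT_{\Delta+1}),\ (1-\tfrac2\Delta)\,\beta_u(q,\TT_\Delta)\big\}.
\end{equation}
\end{theorem}

Part (i) is the conjecture, with the optimal rate, for $q\ge q_0$. Part (ii) gives it for every $q$ up to a loss of one in the degree. We do not prove the full conjecture: the case $3\le q<q_0$ and $\beta_*\le\beta<\beta_u$ remains open on graphs not covered by Theorem~\ref{thm:treelike}. The value of $q_0$ that our estimates give is very large. For a given degree one can do much better; for example, $q\ge5000$ suffices when $\Delta=3$ (Remark~\ref{rem:cubic}).

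On $\ZZ^d$ the relevant threshold is the critical point $\beta_c(q,\ZZ^d)$. Below it, \cite{BGPZ} proved a relaxation time of $n^{1+o(1)}$ on cubes and tori. Yin and Khemani~\cite{YK} obtained the optimal relaxation time $O(n)$ on tori, which gives $t_{\rm mix}=O(n^2)$. We obtain the mixing time predicted in~\cite{BGPZ}.

\begin{theorem}\label{thm:lattice}
Fix $d\ge2$, $q\ge2$ and $0<\beta<\beta_c(q,\ZZ^d)$. The Glauber dynamics mixes optimally, with a constant $C(q,d,\beta)$, on every torus $(\ZZ/m\ZZ)^d$ with $m\ge3$ and on every finite subgraph of $\ZZ^d$.
\end{theorem}

The three theorems have a common source. For $A\subseteq V$, let $\phi^A_\beta$ be the random-cluster measure on $G$ with parameters $p=1-e^{-\beta}$ and $q$ in which the vertices of $A$ are wired together.

\begin{definition}\label{def:summable}
The graph $G$ is \emph{$M$-summable at $\beta$} if there is $\Gamma:V\times V\to[0,\infty)$ such that, for all $A\subseteq V$, $v\in V$ and $r\ge0$,
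\[
 \phi_\beta^A(v\conn A)\le\sum_{u\in A}\Gamma(v,u)
 \qquad\text{and}\qquad
 \sum_{u:\,\dist(u,v)\ge r}\big(\Gamma(v,u)+\Gamma(u,v)\big)\le Me^{-r/M}.
\]
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $0<\beta<\beta'$, and let $G$ have maximum degree at most $\Delta$ and be $M$-summable at $\beta'$. Then the Glauber dynamics mixes optimally with a constant $C(q,\Delta,\beta,\beta',M)$. The same holds for arbitrary edge-dependent couplings in $[0,\beta]$.
\end{theorem}

\begin{remark}
The proof of~\cite[Corollary~6.3]{BGPZ} shows that, on a bounded-degree graph, a modified log-Sobolev constant of order $1/n$ for the Glauber dynamics makes each Swendsen--Wang step contract entropy by a constant factor. So the Swendsen--Wang dynamics mixes in $O(\log n)$ steps in all the settings above.
\end{remark}

\subsection{Proof ideas}

\paragraph{From summability to the log-Sobolev inequality.}
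We raise the couplings from $0$ to $\beta$ and carry a test function along the resulting path of Gibbs measures. This strategy is that of Yin and Khemani~\cite{YK}, and it goes back to quasi-adiabatic continuation~\cite{HW05}. They realize such a path by quasi-local Markov and unitary evolutions and deduce a spectral gap on lattices from Lieb--Robinson bounds. The two flows of Section~\ref{sec:flows} are of these two kinds. A transport along the temperature path also appears in work of Chen, Ding and Lu~\cite{CDL} on log-Sobolev inequalities for quantum Gibbs samplers.

Our setting needs three further ingredients. First, on a graph of exponential growth, balls are too large to serve as update blocks. We write the derivative of $\log\mu$ as a sum of pieces supported on neighborhoods of clusters, whose sup norms have exponential tails in the \emph{volume}. The construction explores a cluster while averaging over a neighborhood of the explored part, an idea suggested by the shattering--escape argument of~\cite{BGPZ}. Second, we use the Markov flow to simulate an update of any set $S$ by single-site updates near $S$ at a cost of only $e^{\eps|S|}$. The exponential tails pay for this. Third, the unitary flow changes entropy at a rate bounded by block \emph{variances}, so these quadratic estimates suffice for~\eqref{eq:lsi}.

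\paragraph{Checking summability.}
On treelike graphs and lattices this uses standard tools. Theorem~\ref{thm:general}(ii) comes from a one-vertex inequality in the spirit of Simon~\cite{Sim80}. Part (i) needs a comparison that is exact at $\beta_u$, although no self-avoiding-walk reduction is available. We show by the FKG inequality that, \emph{as long as the fields are strong}, the tree recursion is an upper bound on every graph. For large $q$ the obstruction to uniqueness lies in this strong-field range. Once the recursion has passed it, a union bound over open paths is enough.

\subsection{AI disclosure}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\section{Proof of the main criterion: Theorem~\ref{thm:criterion}}\label{sec:criterion}

In Sections~\ref{sec:criterion} and~\ref{sec:decomposition} we assume the hypotheses of Theorem~\ref{thm:criterion}. Constants depend only on $q,\Delta,\beta,\beta',M$, and on $\eps$ where it appears.

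For $S\subseteq V$ let $S^r$ be the set of vertices within distance $r$ of $S$, so that $|S^r|\le\Delta^{r+1}|S|$ and $|S^1|\le(\Delta+1)|S|$. For $J\in[0,\beta]^E$ let $\mu_J(\sigma)\propto\exp(\sum_{e=xy}J_e\one\{\sigma_x=\sigma_y\})$. With respect to the measure under discussion, $\|\cdot\|$ is the $L^2$ norm, $\E_S$ is the conditional expectation given $\sigma_{V\setminus S}$, and
\[
 Q_S=I-\E_S,\qquad \cV_S(g)=\|Q_Sg\|^2,\qquad \cD_S(g)=\sum_{v\in S}\cV_{\{v\}}(g).
\]
The sum in~\eqref{eq:lsi} is $\cD_V(g)$. The conditional law of $\sigma_S$ is within a factor $e^{\beta\Delta|S|}$ of uniform, so the Efron--Stein inequality gives the crude bound
\begin{equation}\label{eq:crude}
 \cV_S(g)\le e^{C|S|}\cD_S(g).
\end{equation}
Summability enters only through the following statement, proved in Section~\ref{sec:decomposition}.

\begin{proposition}\label{prop:decomposition}
There are $\gamma,K>0$ such that, for every $J\in[0,\beta]^E$ and every edge $e=xy$,
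\[
 \one\{\sigma_x=\sigma_y\}-\mu_J(\sigma_x=\sigma_y)=\sum_Th_{e,T}(\sigma),
\]
where $T$ ranges over connected sets containing $x$ and $y$, and:
\begin{enumerate}[(i)]
\item $h_{e,T}$ depends only on the spins in $T^1$, and $\E_Th_{e,T}=0$;
\item $|h_{e,T}|\le a_{e,T}$, for numbers satisfying $\beta\sum_e\sum_{T\ni v}a_{e,T}|T|e^{\gamma|T|}\le K$ for every $v\in V$.
\end{enumerate}
Both $h_{e,T}$ and $a_{e,T}$ are continuous in $J$ as long as the set $\{e:J_e>0\}$ is fixed.
\end{proposition}

\subsection{Two flows}\label{sec:flows}

Fix $J\in[0,\beta]^E$, a set $E'\subseteq E$, and a cutoff $L\in\mathbb N\cup\{\infty\}$. For $t\in[0,1]$ let $\mu_t$ have couplings $tJ_e$ on $E'$ and $J_e$ elsewhere. Apply Proposition~\ref{prop:decomposition} to $\mu_t$, and put $h_T=\sum_{e\in E'}J_eh_{e,T}$ and $a_T=\sum_{e\in E'}J_ea_{e,T}$. These are bounded and continuous in $t\in(0,1]$. We display the dependence on $t$, as a superscript, only when needed. Then $|h_T|\le a_T$,
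\begin{equation}\label{eq:load}
 \sum_{T\ni v}a_T|T|e^{\gamma|T|}\le K\quad\text{for all }v,
\end{equation}
and
\begin{equation}\label{eq:derivative}
 \partial_t\log\mu_t=\sum_{|T|\le L}h_T+h_{>},\qquad |h_{>}|\le\delta:=K|E'|e^{-\gamma L}.
\end{equation}
Define
\[
 \cL_Tg=\E_T[(a_T+h_T)g]-a_Tg,\qquad
 \cA_Tg=\tfrac12\big(h_TQ_Tg+\E_T[h_TQ_Tg]\big).
\]
The operator $\cL_T=-a_TQ_T+\E_Th_TQ_T$ is a Markov generator: at rate $a_T$ it redraws $\sigma_T$ from its conditional law tilted by $1+h_T/a_T$. Either choice $\cB_T\in\{\cL_T,\cA_T\}$ satisfies $\|\cB_Tg\|\le2a_T\|Q_Tg\|$, and commutes with $\E_{\{v\}}$ when $v\notin T^1$. Expanding $u=Q_Tu+\E_Tu$ and using $\E_Th_T=0$ gives
\begin{equation}\label{eq:energy}
 \E_T[h_Tu^2-2u\cA_Tu]=0,\qquad
 \E_T[h_Tu^2-2u\cL_Tu]=\E_T[(2a_T+h_T)(Q_Tu)^2]\ge0.
\end{equation}

\begin{lemma}\label{lem:gradient}
Let $g_t$ solve $\partial_tg_t=-\sum_{|T|\le L}\cB_Tg_t$ with $g_1=g$, where $\cB=\cL$ or $\cB=\cA$. Suppose that $W\subseteq V$ and $\kappa$ satisfy
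\begin{equation}\label{eq:kappa}
 \sum_{|T|\le L}a_T|T|\,\cV_T(u)\le\kappa\,\cD_W(u)\qquad\text{for all }u\text{ and all }t.
\end{equation}
Then $\cD^t_W(g_t)\le e^{\delta+(\Delta+1)(3K+2\kappa)}\,\cD^1_W(g)$ for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
Fix $v$ and put $u=Q_{\{v\}}g_t$. The function $\partial_t(\E_{\{v\}}g_t)$ does not depend on $\sigma_v$, so it is orthogonal to $u$. Hence
\[
 \frac d{dt}\cV_{\{v\}}(g_t)=\E[h_{>}u^2]+\sum_{|T|\le L}\E\big[h_Tu^2-2u\,\cB_Tg_t\big].
\]
If $v\notin T^1$, then $\E[u\cB_Tg_t]=\E[u\cB_Tu]$, and the term for $T$ is nonnegative by~\eqref{eq:energy}. If $v\in T^1$, the term is at least
\[
 -a_T\|u\|^2-4a_T\|u\|\|Q_Tg_t\|\ge-a_T\big(3\cV_{\{v\}}(g_t)+2\cV_T(g_t)\big).
\]
Sum over $v\in W$ and use~\eqref{eq:load} and~\eqref{eq:kappa}. This gives
$\frac d{dt}\cD_W(g_t)\ge-\big(\delta+(\Delta+1)(3K+2\kappa)\big)\cD_W(g_t)$, and we integrate from $t$ to $1$.
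\end{proof}

\subsection{Simulating a block update at subexponential cost}

\begin{proposition}\label{prop:block}
For every $\eps>0$ there are $R$ and $C$ such that, under $\mu_J$ for any $J\in[0,\beta]^E$,
\[
 \cV_S(g)\le Ce^{4\eps|S|}\,\cD_{S^R}(g)\qquad\text{for all }S\subseteq V\text{ and all }g.
\]
\end{proposition}

\begin{proof}
Choose $\ell$ with $e^{2(\Delta+1)K}/\ell\le1-e^{-\eps}$, and then $L$ with $K\Delta^{\ell+2}e^{-\gamma L}\le\eps$. Let $\Lambda=S^\ell$, let $W=S^{\ell+L}$, and let $E'$ be the set of edges with an endpoint in $\Lambda$. Then $\delta\le\eps|S|$. Every $T$ with $a_T>0$ and $|T|\le L$ is connected and meets $\Lambda$, so it lies in $W$. By~\eqref{eq:crude} and~\eqref{eq:load}, condition~\eqref{eq:kappa} holds with $\kappa=Ke^{CL}$. Below, sums over $T$ are restricted to $|T|\le L$.

\smallskip\noindent\emph{Step 1: a forward and a backward process.}
Let $(X_t)_{t\in[0,1]}$ have generator $\cL=\sum_T\cL_T$ and $X_0\sim\mu_0$. Let $(Y_t)$ run backward in time from $Y_1\sim\mu_1$, with generator $\hat\cL=-\sum_T(a_T+h_T)Q_T$. Thus $Y$ makes a heat-bath update of $T$ at the state-dependent rate $a_T+h_T$. Fix a configuration $\eta$ and put
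\[
 p_t(\sigma)=\mu_0(\eta)\,\PP(X_t=\sigma\mid X_0=\eta),\qquad
 \hat p_t(\sigma)=\mu_t(\sigma)\,\PP(Y_0=\eta\mid Y_t=\sigma).
\]
The adjoint of $\cL$ in $L^2(\mu_t)$ is $\hat\cL+\sum_Th_T$. So Kolmogorov's equations and~\eqref{eq:derivative} give $\partial_tp=p\cL$ and $\partial_t\hat p=\hat p\cL+h_{>}\hat p$, with $p_0=\hat p_0$. By the Feynman--Kac formula, $e^{-\delta}p_t\le\hat p_t\le e^\delta p_t$. Therefore
\begin{equation}\label{eq:laws}
 {\rm Law}(X_t)\le e^\delta\mu_t,\qquad {\rm Law}(Y_0,Y_1)\le e^\delta\,{\rm Law}(X_0,X_1).
\end{equation}

\noindent\emph{Step 2: an energy bound.}
Let $g_t(\sigma)=\E[g(X_1)\mid X_t=\sigma]$, which is the flow of Lemma~\ref{lem:gradient} with $\cB=\cL$. Let $\bar g=\E^0_\Lambda g_0$, a function of the spins outside $\Lambda$. Since $g_t(X_t)$ is a martingale,
\[
 \E\big(g(X_1)-\bar g(X_0)\big)^2=\cV^0_\Lambda(g_0)+\int_0^1\E\big[(\cL g_t^2-2g_t\cL g_t)(X_t)\big]\,dt.
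\]
Under $\mu_0$ the spins in $\Lambda$ are independent of each other and of the rest, so $\cV^0_\Lambda\le\cD^0_W$. The function $\cL g_t^2-2g_t\cL g_t$ is nonnegative. By~\eqref{eq:energy}, its $\mu_t$-mean is at most $3\sum_Ta_T\cV_T(g_t)\le3\kappa\cD^t_W(g_t)$. Using both parts of~\eqref{eq:laws} and Lemma~\ref{lem:gradient}, we get
\begin{equation}\label{eq:backward-energy}
 \E\big(g(Y_1)-\bar g(Y_0)\big)^2\le Ce^{3\delta}\,\cD^1_W(g).
\end{equation}

\noindent\emph{Step 3: coupling two backward processes.}
Obtain $Y_1'$ from $Y_1$ by a heat-bath update of $S$. Then $Y_1'\sim\mu_1$ and $\E(g(Y_1)-g(Y_1'))^2=2\cV_S^1(g)$. Give each $T$ a Poisson clock of rate $2a_T$, independently of $(Y_1,Y_1')$. When it rings, each copy makes a heat-bath update of $T$ with probability $(a_T+h_T)/(2a_T)$, and the two copies use the same auxiliary random variables. Such a move reads only the spins in $T^1$ and changes only those in $T$.

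For $x\in S$, let $D_x$ start from $\{x\}$ at time $1$ and absorb $T$ whenever the clock of $T$ rings while $T^1\cap D_x\ne\emptyset$. The two copies always agree outside $\bigcup_{x\in S}D_x$, and each $D_x$ is connected. By~\eqref{eq:load}, $|D_x|$ grows at expected rate at most $2(\Delta+1)K|D_x|$. So at time $0$ we have $\E|D_x|\le e^{2(\Delta+1)K}$, and $\PP(|D_x|\le\ell)\ge e^{-\eps}$. These events are decreasing in the set of rings. By Harris's inequality for Poisson processes~\cite[Theorem~20.4]{LP}, their intersection $\mathcal G$ over $x\in S$ has probability at least $e^{-\eps|S|}$.

On $\mathcal G$ we have $Y_0=Y_0'$ outside $\Lambda$, so $\bar g(Y_0)=\bar g(Y_0')$. Since $\mathcal G$ is independent of $(Y_1,Y_1')$,
\[
 2e^{-\eps|S|}\cV^1_S(g)\le\E\big[\one_{\mathcal G}(g(Y_1)-g(Y_1'))^2\big]\le4\,\E\big(g(Y_1)-\bar g(Y_0)\big)^2.
\]
Now~\eqref{eq:backward-energy} proves the claim, with $R=\ell+L$.
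\end{proof}

\subsection{The log-Sobolev inequality}

Let $\Theta(x)=x^2\log x^2$, a $C^1$ function on $\mathbb R$.

\begin{lemma}\label{lem:entropy}
For every $g$ and $T$, we have $\big|\E_T[h_T\Theta(g)-\Theta'(g)\cA_Tg]\big|\le18a_T\,\E_T[(Q_Tg)^2]$.
\end{lemma}

\begin{proof}
Fix the spins outside $T$, drop the subscripts on $a$ and $h$, and let $X$ be the quantity inside the absolute value. By the first identity in~\eqref{eq:energy}, $X$ is multiplied by $c^2$ when $g$ is multiplied by $c\in\mathbb R$. So we may assume $\E_Tg^2=1$ and $m:=\E_Tg\ge0$. Put $k=\E_T[hg]$, so that $2\cA_Tg=hg-hm+k$. Then
\[
 X=\E_T\big[g\log(g^2)\,(hm-k)\big]-\E_T[hg^2].
\]
Write $x\log x^2=2(x-1)+r(x)$. Then $|r(x)|\le4(x-1)^2$ for all real $x$; this follows from $y-1\le y\log y\le y^2-y$ with $y=|x|$. Since $\E_T[2(g-1)(hm-k)]=2k$ and $\E_T[hg^2]=\E_T[h(g-1)^2]+2k$,
\[
 X=\E_T[r(g)(hm-k)]-\E_T[h(g-1)^2].
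\]
As $|hm-k|\le2a$, we get $|X|\le9a\,\E_T(g-1)^2=18a(1-m)\le18a(1-m^2)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:criterion}}}]
Take $E'=E$ and $L=\infty$, so that $\delta=0$, $\mu_0$ is uniform, and $\mu_1=\mu_J$. By Proposition~\ref{prop:block} with $\eps=\gamma/4$ and by~\eqref{eq:load}, under every $\mu_t$,
\[
 \sum_Ta_T|T|\,\cV_T\le C\sum_Ta_T|T|e^{\gamma|T|}\,\cD_{T^R}\le C\Delta^{R+1}K\,\cD_V.
\]
So~\eqref{eq:kappa} holds with $W=V$ and a constant $\kappa$. Let $g_t$ be the flow with $\cB=\cA$ and $g_1=g$. Lemma~\ref{lem:gradient} gives $\cD_V^t(g_t)\le C\cD_V^1(g)$. By~\eqref{eq:energy}, $\E_{\mu_t}[g_t^2]$ is constant in $t$. Hence, by Lemma~\ref{lem:entropy},
\[
 \frac d{dt}\Ent_{\mu_t}(g_t^2)=\sum_T\E\big[h_T\Theta(g_t)-\Theta'(g_t)\cA_Tg_t\big]\le18\kappa\,\cD^t_V(g_t)\le C\cD_V^1(g).
\]
Log-Sobolev inequalities tensorize~\cite{DSC}, so $\Ent_{\mu_0}(g_0^2)\le C\cD^0_V(g_0)$. Integrating in $t$ proves~\eqref{eq:lsi}.

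For the mixing time, combine~\eqref{eq:lsi} with $\Var\sqrt f\le\Ent f$ under each single-site conditional law. This gives $\Ent f\le C\sum_v(\Ent f-\Ent\E_{\{v\}}f)$. By convexity, one Glauber step contracts relative entropy by the factor $1-1/(Cn)$. The initial relative entropy is $O(n)$, so Pinsker's inequality gives $t_{\rm mix}=O(n\log n)$.
\end{proof}

\section{The local decomposition}\label{sec:decomposition}

We now prove Proposition~\ref{prop:decomposition}. The random-cluster measure with $A$ wired is
\[
 \phi_J^A(\omega)\propto q^{k_A(\omega)}\prod_{e}(e^{J_e}-1)^{\omega_e},\qquad\omega\in\{0,1\}^E,
\]
where $k_A$ counts the open clusters that avoid $A$. For $|A|\le1$ it is the free measure $\phi_J$. We write $C_v$ for the cluster of $v$.

We use the following standard facts~\cite{Gri06}. These measures satisfy the FKG lattice condition and increase with $J$ and $A$. In the Edwards--Sokal coupling, given $\sigma\sim\mu_J$, each monochromatic edge $e$ is open independently with probability $1-e^{-J_e}$. Given $\sigma_A$, the configuration $\omega$ has law $\phi^A_J$ conditioned on a decreasing event, namely that differently colored vertices of $A$ are not connected. Given also $\omega$, the clusters avoiding $A$ have independent uniform colors.

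\subsection{The exploration process}

Fix a nonempty $A\subseteq V$ and an order on $E$. Starting from $U=A$, repeatedly test the first untested edge with exactly one endpoint in $U$, and add its other endpoint to $U$ if it is open. A \emph{record} $\rho$ is a sequence of outcomes of the first few tests. We write $U_\rho$ for the resulting set and $P(\rho)$ for the probability of $\rho$ under $\phi^A_J$. A record has at most $\Delta|U_\rho|$ tests. It is \emph{complete} if no edge remains to be tested. The next lemma is a version of the usual disagreement coupling~\cite{BM94,Ale98}.

\begin{lemma}\label{lem:coupling}
One can couple $\sigma\sim\mu_J$ with a run of the exploration so that:
\begin{enumerate}[(a)]
\item the run has law $P$ and is independent of $\sigma_A$;
\item the probability $\PP(\rho\mid\sigma)$ that the run begins with $\rho$ depends only on the spins in $A$ and at the endpoints of the edges tested in $\rho$;
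\item given $\sigma_A$ and a complete record $\rho$, the spins outside $U_\rho$ follow the Potts measure on $G-U_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $(\sigma,\omega)$ from the Edwards--Sokal coupling. When $e$ is tested, let $p$ be the probability that $\omega_e=1$ given $\sigma_A$ and the values of $\omega$ on the edges tested so far. Let $\bar p$ be the $\phi_J^A$-probability that $e$ is open given the record so far. Inductively the record dominates $\omega$ on the tested edges, so $p\le\bar p$ by FKG. Report $e$ as open if $\omega_e=1$, and otherwise report it as open with probability $(\bar p-p)/(1-p)$, using fresh randomness.

The report is open with conditional probability $\bar p$, which gives (a). Given $\sigma$, the variables $\omega_e$ are independent with laws determined by the endpoint spins, which gives (b). At completion every tested edge meets $U_\rho$, and all edges leaving $U_\rho$ are closed in $\omega$. The Edwards--Sokal weight then factorizes, which gives (c).
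\end{proof}

\subsection{Tail bounds and ratio mixing}

\begin{lemma}\label{lem:tails}
There are $\lambda,C>0$ such that $\phi_J[e^{2\lambda|C_v|}]\le C$ for all $v$ and all $J\in[0,\beta]^E$.
\end{lemma}

\begin{proof}
This is Hutchcroft's argument~\cite{Hut20}. We use the OSSS inequality of~\cite{DRT19} in the form given in~\cite[Section~2.3]{Hut20}. Let $\nu$ be a measure on $\{0,1\}^I$ satisfying the FKG lattice condition, let $f$ and $g$ be $\{0,1\}$-valued with $f$ increasing, and suppose that a decision tree computes $g$ and queries $i$ with probability $\delta_i$. Then $\Cov_\nu(f,g)\le\sum_i\delta_i\Cov_\nu(f,\omega_i)$.

Consider $\phi_t$, with all couplings equal to $t\in[\beta,\beta']$. Summability for singletons $A$ gives $\phi_t[|C_u|]\le M$ for all $u$. Mark each vertex independently with probability $1-e^{-1/k}$. Let $f=\one\{|C_v|\ge k\}$, and let $g$ indicate that $C_v$ contains a mark. Compute $g$ by revealing all marks and then exploring the clusters of the marked vertices. Each edge is queried with probability at most $2M/k$, the marks are independent of $f$, and $\Cov(f,g)\ge(1-e^{-1}-M/k)\phi_t[f]$. Therefore
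\[
 \frac d{dt}\phi_t[f]=\frac{e^t}{e^t-1}\sum_e\Cov(f,\omega_e)\ge\Big(\frac k{4M}-\frac12\Big)\phi_t[f].
\]
Integrating gives $\phi_\beta(|C_v|\ge k)\le\exp\big(-(\beta'-\beta)(\frac k{4M}-\frac12)\big)$, and $\phi_J$ is dominated by $\phi_\beta$.
\end{proof}

\begin{lemma}\label{lem:ratio}
For every $\eps>0$ there is $R$ such that, for all $J\in[0,\beta]^E$, all nonempty $S\subseteq V$ and all functions $F$ of $\sigma_S$,
\[
 |\E_{S^R}F|\le e^{\eps|S|}\,\E|F|\qquad\text{pointwise}.
\]
\end{lemma}

\begin{proof}
Let $1\le r<R$, $W=V\setminus S^R$ and $A=S\cup W$. Let $E_0$ be the set of edges leaving $S^r$, and let $X$ be the set of their endpoints. Multiply the couplings on $E_0$ by $s\in[0,1]$, and let $Z_s(\xi,\tau)$ be the partition function with $\sigma_S=\xi$ and $\sigma_W=\tau$. The quantity
\[
 \Psi(s)=\log\frac{Z_s(\xi,\tau)Z_s(\xi',\tau')}{Z_s(\xi',\tau)Z_s(\xi,\tau')}
\]
vanishes at $s=0$. Also $\partial_s\log Z_s=\sum_{e=xy\in E_0}J_e\,\PP(\sigma_x=\sigma_y)$, the probability being taken under the given boundary condition on $A$. By Lemma~\ref{lem:coupling}(a) and (c), changing that boundary condition changes $\PP(\sigma_x=\sigma_y)$ by at most $\phi_{\beta'}^A(x\conn A)+\phi^A_{\beta'}(y\conn A)$. The set $X\subseteq S^{r+1}$ is at distance at least $r$ from $S$ and at least $R-r$ from $W$. So
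\[
 \Psi(1)\le2\beta\Delta\sum_{x\in X}\sum_{u\in A}\Gamma(x,u)\le2\beta\Delta M\big(e^{-r/M}+\Delta^{r+2}e^{-(R-r)/M}\big)|S|.
\]
Choosing $r$ and then $R$ makes this at most $\eps|S|$. Thus $\mu_J(\xi\mid\tau)\mu_J(\xi'\mid\tau')\le e^{\eps|S|}\mu_J(\xi'\mid\tau)\mu_J(\xi\mid\tau')$. Summing over $\xi'$ and averaging over $\tau'$ gives $\mu_J(\xi\mid\tau)\le e^{\eps|S|}\mu_J(\xi)$.
\end{proof}

\subsection{Telescoping along the exploration}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:decomposition}}}]
Take $\lambda$ from Lemma~\ref{lem:tails}, $R$ from Lemma~\ref{lem:ratio} with $\eps=\lambda/(3\Delta+3)$, and $\gamma=\lambda/(3\Delta^{R+2})$. Fix $e=xy$, let $F=\one\{\sigma_x=\sigma_y\}-\mu_J(\sigma_x=\sigma_y)$, and apply Lemma~\ref{lem:coupling} with $A=\{x,y\}$. For each record $\rho$ put
\[
 F_\rho(\sigma)=F(\sigma)\,\PP(\rho\mid\sigma),\qquad T_\rho=U_\rho^{R+1}.
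\]
The records form a tree rooted at the empty record $\emptyset$, and we write $\rho^-$ for the parent of $\rho$. Define
\[
 h_\emptyset=F-\E_{T_\emptyset}F,\qquad h_\rho=\E_{T_{\rho^-}}F_\rho-\E_{T_\rho}F_\rho\quad(\rho\neq\emptyset).
\]
If $\rho$ is not complete, then $F_\rho$ is the sum of $F_{\rho'}$ over its children $\rho'$. If $\rho$ is complete and $\psi$ is a function of the spins outside $U_\rho$, then Lemma~\ref{lem:coupling}(a) and (c) give
\[
 \E[F_\rho\psi]=\E[F]\,P(\rho)\,\mu_{G-U_\rho}[\psi]=0.
\]
So $\E_{U_\rho}F_\rho=0$, and hence $\E_{T_\rho}F_\rho=0$. The sum $\sum_\rho h_\rho$ therefore telescopes to $F$.

Since $T_{\rho^-}\subseteq T_\rho$, we have $\E_{T_\rho}h_\rho=0$. By Lemma~\ref{lem:coupling}(b), $F_\rho$ is a function of the spins in $U_{\rho^-}^1$. So $h_\rho$ depends only on the spins in $T_\rho^1$. Moreover $\E|F_\rho|\le P(\rho)$, so Lemma~\ref{lem:ratio} bounds $|\E_{T_{\rho^-}}F_\rho|$ by $e^{\lambda|U_\rho|/3}P(\rho)$. The same bound holds for its average $\E_{T_\rho}F_\rho$. Thus, also for $\rho=\emptyset$,
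\[
 |h_\rho|\le a_\rho:=2e^{\lambda|U_\rho|/3}P(\rho).
\]
Let $h_{e,T}$ and $a_{e,T}$ be the sums of $h_\rho$ and $a_\rho$ over the records with $T_\rho=T$. Part (i) and the continuity statement follow from the construction.

It remains to prove the bound in (ii). A run ends at $U=C_x\cup C_y$. It passes through at most $1+\Delta|U|$ records, each with $U_\rho\subseteq U$ and $|T_\rho|\le\Delta^{R+2}|U|$. Since $\phi_J^{\{x,y\}}\le q\phi_J$ pointwise,
\[
 \sum_{T\ni v}a_{e,T}|T|e^{\gamma|T|}\le C\sum_{u\in\{v\}^{R+1}}\phi_J\big[\one\{u\in C_x\cup C_y\}\,e^{\lambda|C_x\cup C_y|}\big].
\]
For fixed $u$, the sum over all edges of the last expectation is at most
\[
 \sum_x\sum_{y\sim x}\phi_J\big[\one\{x\in C_u\}\,e^{\lambda|C_u\cup C_y|}\big]\le C\Delta\,\phi_J\big[|C_u|e^{\lambda|C_u|}\big]\le C'.
\]
Here we used Lemma~\ref{lem:tails} twice. The first time, we conditioned on $C_u$ and noted that the configuration outside $C_u$ is a free random-cluster configuration with some couplings set to zero.
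\end{proof}

\section{Locally treelike graphs}\label{sec:treelike}

In Sections~\ref{sec:treelike} and~\ref{sec:general} we verify summability at an inverse temperature $\beta'$. We write
\[
 b=\Delta-1,\qquad B=e^{\beta'},\qquad w=B-1,\qquad m_v=\phi_{\beta'}^A(v\conn A),
\]
where $A$ is an arbitrary nonempty set. The tree recursion is expressed by the increasing bijection $f:[1,\infty)\to[1,B)$,
\[
 f(R)=\frac{BR+q-1}{R+B+q-2}.
\]
By~\eqref{eq:betau}, if $\beta'<\beta_u(q,\TT_\Delta)$ then $f(x^b)<x$ for all $x>1$. Letting $x\to1$ in~\eqref{eq:betau} also gives $w/(w+q)<1/b$.

\begin{lemma}\label{lem:iterate}
Let $N$ be a symmetric nonnegative matrix with row sums at most $\theta<1$, such that $N(v,u)=0$ when $\dist(u,v)>R$. Suppose that $m_v\le(Nm)_v$ for every $A$ and every $v\notin A^R$. Then $G$ is $M$-summable at $\beta'$ for some $M(\Delta,R,\theta)$.
\end{lemma}

\begin{proof}
Let $N_0(v,u)=\one\{\dist(u,v)\le R\}$. Then $m\le N_0\one_A+Nm$, and iterating gives $m\le\Gamma\one_A$ with $\Gamma=\sum_{k\ge0}N^kN_0$. The $k$th term has row and column sums at most $\theta^k\Delta^{R+1}$, and vanishes beyond distance $(k+1)R$.
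\end{proof}

The next proof bounds the total influence of a sphere on its center, as in~\cite{MSW07,MS13}.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:treelike}}}]
Fix $\beta'\in(\beta,\beta_u)$ and $s\in(\frac w{w+q},\frac1b)$. By uniqueness, the wired probability that the root of $\TT_\Delta$ is connected to depth $\ell$ tends to $0$ as $\ell\to\infty$~\cite{Hag96}. By the Edwards--Sokal coupling and monotonicity, we can therefore fix $\ell$ with the following property. If the ball of radius $\ell$ around a vertex is a tree of maximum degree at most $\Delta$ with no pinned spins, then, whatever the spins outside, the marginal $\pi$ of that vertex satisfies
\begin{equation}\label{eq:contraction}
 \max_c\frac{w\pi(c)}{1+w\pi(c)}\le s.
\end{equation}
Since $bs<1$, we can choose $R_1<R_0$ such that
\[
 \Delta b^{R_1}s^{R_1-2\ell-1}\le\tfrac14,\qquad \Delta b^{R_0}s^{R_0-R_1-2\ell-1}\le\tfrac14.
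\]

Let $v\notin A^{R_0}$. If the ball of radius $R_1$ around $v$ is a tree, put $(r,R)=(0,R_1)$. Otherwise it contains the only cycle in the ball of radius $R_0$, and we put $(r,R)=(R_1,R_0)$. In both cases, every edge of the ball of radius $R$ with an endpoint at depth greater than $r$ is a bridge of that ball. Let $\partial$ be the sphere of radius $R$, and let $\psi(\tau)=\mu_{\beta'}(\sigma_v=1\mid\sigma_\partial=\tau)$.

Fix $u\in\partial$ and the spins on $\partial\setminus\{u\}$. Let $u=y_0,y_1,\dots,y_k$, with $k=R-r$, be the path from $u$ to depth $r$. Then $\sigma_{y_0},\dots,\sigma_{y_k},\sigma_v$ is a Markov chain. Let $\pi_i$ be the marginal of $y_i$ after the edge $y_{i-1}y_i$ is deleted. Given $\sigma_{y_{i-1}}=c$, the law of $\sigma_{y_i}$ is a mixture of $\pi_i$ and the point mass at $c$, the latter having weight $w\pi_i(c)/(1+w\pi_i(c))$. For $\ell<i<k-\ell$, inequality~\eqref{eq:contraction} applies to $\pi_i$, so this step contracts total variation distance by the factor $s$. Hence changing $\tau_u$ changes $\psi$ by at most $s^{k-2\ell-1}$.

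Now draw $\omega\sim\phi^A_{\beta'}$ and color the clusters avoiding $A$ independently. Coloring the remaining vertices with $1$, or with $2$, gives configurations $\sigma$ and $\sigma'$ with laws $\mu_{\beta'}(\cdot\mid\sigma_A\equiv1)$ and $\mu_{\beta'}(\cdot\mid\sigma_A\equiv2)$. They differ exactly at the vertices connected to $A$. So
\[
 m_v=\E[\psi(\sigma_\partial)-\psi(\sigma'_\partial)]\le s^{R-r-2\ell-1}\sum_{u\in\partial}m_u.
\]
Lemma~\ref{lem:iterate} now applies, with $\theta=1/2$ and
\[
 N(v,u)=s^{R_1-2\ell-1}\one\{\dist(u,v)=R_1\}+s^{R_0-R_1-2\ell-1}\one\{\dist(u,v)=R_0\}.
\]
Theorem~\ref{thm:criterion} gives optimal mixing. Finally, with probability $1-o(1)$, every ball of fixed radius in a random $\Delta$-regular graph contains at most one cycle~\cite[Lemma~2.1]{LS10}.
\end{proof}

\section{General graphs of bounded degree}\label{sec:general}

In this section $G$ is any graph of maximum degree at most $\Delta$.

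\subsection{A one-vertex inequality}

\begin{lemma}\label{lem:onevertex}
Suppose that $(\Delta-s)(B^s-1)<s(B+q-1)$ for $s=1,\dots,\Delta-1$. Then $G$ is $M$-summable at $\beta'$ for some $M(q,\Delta,\beta')$.
\end{lemma}

\begin{proof}
Let $v\notin A$ have degree $k$, and condition on all edges not incident to $v$. These edges split the neighbors of $v$ into groups. One group, of size $s\ge0$, consists of the neighbors connected to $A$, and the others correspond to clusters avoiding $A$. Attaching $v$ to any group lowers $k_A$ by one. So the groups are attached to $v$ independently, a group of size $j$ with probability $\pi_j=(B^j-1)/(B^j+q-1)$, which increases in $j$.

Let $P_u$ be the conditional probability of $u\conn A$. Then $P_v=\pi_s$, and
\[
 \sum_{u\sim v}(P_u-P_v)\ge s+(k-s)\pi_s\pi_1-k\pi_s=(1-\pi_s)\Big[s-(k-s)\frac{B^s-1}{B+q-1}\Big].
\]
For $s\ge1$ the right side is at least some $c_0(q,\Delta,\beta')>0$. For $s=0$ both it and $P_v$ vanish. Averaging gives $\sum_{u\sim v}(m_u-m_v)\ge c_0m_v$, that is,
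\[
 (\Delta+c_0)m_v\le(\Delta-\deg v)m_v+\sum_{u\sim v}m_u.
\]
Apply Lemma~\ref{lem:iterate} with $R=1$ and $\theta=\Delta/(\Delta+c_0)$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:general}(ii) and of~\eqref{eq:compare}}}]
The ratio $(B^s-1)/(B+q-1)$ increases with $B$. So Lemma~\ref{lem:onevertex} applies at any $\beta'\in(\beta,\beta_*)$, and Theorem~\ref{thm:criterion} gives (ii).

For~\eqref{eq:compare}, substitute $x=1+wy$. For an integer $j\ge2$, the inequality $f(x^j)\ge x$ becomes
\begin{equation}\label{eq:nonunique}
 (1-y)\big((1+wy)^j-1\big)\ge y(q+w).
\end{equation}
So if~\eqref{eq:nonunique} holds for some $y\in(0,1)$, then $\log(1+w)\ge\beta_u(q,\TT_{j+1})$. Now take $B=e^{\beta_*}$. For some $y=s/\Delta\in(0,1)$, the number $X=B^{\Delta y}$ satisfies $(1-y)(X-1)=y(q+w)$. Since $B^y\le1+wy$, inequality~\eqref{eq:nonunique} holds with $j=\Delta$. Thus $\beta_*\ge\beta_u(q,\TT_{\Delta+1})$.

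Next let $1+\tilde w=B^{\Delta/(\Delta-2)}$, so that $(1+\tilde wy)^{\Delta-2}\ge X$. Using $(1-y)(X-1)\ge qy$, and hence $(1-y)X\ge1$, we get
\[
 (1-y)\big((1+\tilde wy)^{\Delta-1}-1\big)\ge(1-y)(X-1)+\tilde wy(1-y)X\ge y(q+\tilde w).
\]
Thus $\frac\Delta{\Delta-2}\beta_*\ge\beta_u(q,\TT_\Delta)$.
\end{proof}

\subsection{The tree recursion as an upper bound}

We enlarge the class of models by letting unused degree carry an external field. A \emph{network} consists of a finite simple graph $H$, a set $A$ of vertices pinned to color $1$, and integers $j_u\ge0$ with $\deg_H(u)+j_u\le\Delta$. We say that $u$ carries $j_u$ \emph{units} of field. At \emph{level} $x\in[1,B]$, the network has the Potts measure at $\beta'$, conditioned on $\sigma_A\equiv1$ and tilted by $\prod_ux^{j_u\one\{\sigma_u=1\}}$. A vertex $v\notin A$ is \emph{spare} if $\deg_H(v)+j_v\le b$. For $\ell\ge1$ define
\[
 \cR_\ell(x)=\sup\frac{\PP(\sigma_v=1)}{\PP(\sigma_v=2)},
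\]
where the supremum is over all networks at level $x$ and all spare vertices $v$ with $\dist_H(v,A)\ge\ell$. Clearly $1\le\cR_\ell(x)\le B^b$.

The first part of the next lemma is in the vein of~\cite{Hag99}, and the second is the comparison behind the rank-two bound of~\cite{BBC23}.

\begin{lemma}\label{lem:fkg}
In a network, the random set $I=\{u:\sigma_u=1\}$ is positively associated. In particular, $\cR_\ell(x)$ is nondecreasing in $x$. Moreover, if $O$ is a set of vertices disjoint from $I$, then
\[
 \E\big[B^{|\{u\in O:\sigma_u=2\}|}\bigm|I\big]\ge\psi^{|O|},\qquad\psi:=\frac{B+q-2}{q-1}.
\]
\end{lemma}

\begin{proof}
Let $Z(W)$ be the partition function of the $(q-1)$-state Potts model on $H[W]$, and let $\phi_W$ be its random-cluster measure. Given that $I$ is the complement of $W$, the spins on $W$ follow this model. So the expectation in the statement equals
\[
 \Phi(W,O)=\phi_W\Big[\prod_{\text{clusters }C}\Big(1+\frac{B^{|C\cap O|}-1}{q-1}\Big)\Big].
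\]
The product increases when clusters merge and when $O$ grows. Hence $\Phi(W,O)\ge\psi^{|O|}$. Since $q-1\ge1$, the measure $\phi_W$ increases with $W$, so $\Phi$ increases in both arguments.

For $u\notin W$ with neighborhood $\mathcal N_u$, we have $Z(W\cup\{u\})/Z(W)=(q-1)\Phi(W,W\cap\mathcal N_u)$. Thus $Z$ is log-supermodular. The weight of $I\supseteq A$ is $B^{|E(H[I])|}\,Z(I^c)\prod_{u\in I}x^{j_u}$, which is then log-supermodular as well. The FKG inequality applies. Finally, $\PP(\sigma_v=2)=\PP(v\notin I)/(q-1)$, so the ratio defining $\cR_\ell$ increases with $x$.
\end{proof}

Call a level $x\in(1,B)$ \emph{strong} if
\begin{equation}\label{eq:strong}
 (x-1)^2(x/B)^b\ge(1-x/B)^2.
\end{equation}
Every level in $(1,B)$ above a strong level is strong. The following lemma is the key comparison with the tree.

\begin{lemma}\label{lem:onestep}
If $x$ is strong and $f(\cR_\ell(x))\le x$, then $\cR_{\ell+1}(x)\le x^b$.
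\end{lemma}

\begin{proof}
Let $v$ be a spare vertex at distance at least $\ell+1$ from $A$, with $k\le b-j_v$ neighbors. Let $N_c$ be the number of its neighbors of color $c$, and let $\E^0$ refer to the network with $v$ deleted. The ratio at $v$ is $x^{j_v}\E^0[B^{N_1}]/\E^0[B^{N_2}]$, so it suffices to prove $\E^0[B^{N_1}]\le x^k\E^0[B^{N_2}]$.

Each neighbor of $v$ has lost an edge, so we may give it one extra unit of field. Let $\pi$ be the resulting measure, and let $O$ be the set of neighbors of $v$ whose color is not $1$. If we take back the extra unit from one neighbor $u$, then $u$ is spare and at distance at least $\ell$ from $A$. Its ratio is then at most $R:=f^{-1}(x)$, so under $\pi$ it is at most $xR$. By positive association, every set $U$ of neighbors satisfies
\begin{equation}\label{eq:association}
 \pi(U\subseteq O)\ge\alpha^{|U|},\qquad\alpha:=\frac{q-1}{xR+q-1}.
\end{equation}
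Put $\xi=x/B<1$ and $\Xi=x\psi\ge x$. By Lemma~\ref{lem:fkg}, $\E^0[B^{N_2}]\ge\E^0[\psi^{|O|}]$. Since $\pi$ is the tilt of $\E^0$ by $x^{k-|O|}$,
\[
 \frac{\E^0[B^{N_1}]}{\E^0[B^{N_2}]}\le B^k\,\frac{\pi[\xi^{|O|}]}{\pi[\Xi^{|O|}]}.
\]
So it suffices to show that the following quantity is nonnegative:
\[
 \pi\big[\xi^k\Xi^{|O|}-\xi^{|O|}\big]=\sum_Uc_{|U|}\,\pi(U\subseteq O),\qquad c_j:=\xi^k(\Xi-1)^j-(\xi-1)^j.
\]
For odd $j$, clearly $c_j\ge0$. Condition~\eqref{eq:strong} gives $\xi^k(\Xi-1)^2\ge(1-\xi)^2$, and in particular $\Xi-1\ge1-\xi$. So $c_j\ge0$ for even $j\ge2$ too. For $U=\emptyset$, \eqref{eq:association} is an equality. The sum is therefore at least
\[
 \sum_Uc_{|U|}\alpha^{|U|}=\big(\xi(1+\alpha(\Xi-1))\big)^k-\big(1+\alpha(\xi-1)\big)^k.
\]
This is zero. Indeed, after multiplication by $xR+q-1$ the two bases become $\xi x(R+B+q-2)$ and $\xi(BR+q-1)$, and these agree because $x=f(R)$.
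\end{proof}

\subsection{Counting open paths}

\begin{proposition}\label{prop:paths}
Let $\beta'<\beta_u(q,\TT_\Delta)$. Suppose that there is a strong level $x$ such that
\begin{equation}\label{eq:peierls}
 \frac{bw}q\,z^{b-1}<1,\qquad\text{where}\quad z=B\,\frac{x^b+(q-1)/x}{x^b+q-1}.
\end{equation}
Then $G$ is $M$-summable at $\beta'$ for some $M(q,\Delta,\beta')$.
\end{proposition}

\begin{proof}
Let $x_1=B$ and $x_{\ell+1}=\max\{x,f(x_\ell^b)\}$. Since $f(y^b)<y$ on $[x,B]$, this sequence is nonincreasing and equals $x$ at some finite index $\ell_0$. We claim that $\cR_\ell(x_\ell)\le x_\ell^b$ for all $\ell$. This is trivial for $\ell=1$. If it holds for $\ell$, then $f(\cR_\ell(x_{\ell+1}))\le f(x_\ell^b)\le x_{\ell+1}$, and Lemma~\ref{lem:onestep} gives it for $\ell+1$. Hence
\begin{equation}\label{eq:weakfield}
 \cR_{\ell_0}(y)\le x^b\qquad\text{for }1\le y\le x.
\end{equation}

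Now consider the Edwards--Sokal measure on $G$ with $A$ pinned to color $1$. Its edge marginal is $\phi^A_{\beta'}$. Let $\mathsf p$ be a self-avoiding path with $k$ vertices, all at distance greater than $\ell_0$ from $A$. Let $\mathcal E_{\mathsf p}$ be the event that its edges are open, its chords are closed, and its vertices have color $1$. Let $H$ be $G$ with the vertices of $\mathsf p$ deleted, and let $\E^0$ refer to the Potts measure on $H$ with $A$ pinned. There are $n_{\mathsf p}\le(b-1)k+2$ edges from $\mathsf p$ to $H$. Let $N_1$ count those whose endpoint in $H$ has color $1$.

Give open edges weight $w$ and closed edges weight $1$, and let $Z_H$ be the total weight on $H$. The weight of $\mathcal E_{\mathsf p}$ is $w^{k-1}Z_H\E^0[B^{N_1}]$. The total weight on $G$ is at least $q^kZ_H$, as we see by closing all edges that meet $\mathsf p$. So
\[
 \PP(\mathcal E_{\mathsf p})\le w^{k-1}q^{-k}\,\E^0[B^{N_1}].
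\]
Tilting $\E^0$ by $y^{N_1}$ gives a network at level $y$, with one unit of field for each of the $n_{\mathsf p}$ edges. The endpoint of such an edge is at distance at least $\ell_0$ from $A$, and becomes spare when one of its units is removed. By~\eqref{eq:weakfield}, for $y\le x$ it has color $1$ with probability at most $yx^b/(yx^b+q-1)$. Hence
\[
 \frac d{dy}\log\E^0[y^{N_1}]\le\frac{n_{\mathsf p}\,x^b}{yx^b+q-1}\qquad(1\le y\le x).
\]
Integrate this and use $B^{N_1}\le(B/x)^{n_{\mathsf p}}x^{N_1}$ to get $\E^0[B^{N_1}]\le z^{n_{\mathsf p}}$. Since $z\ge B/x\ge1$, we conclude that
\[
 \PP(\mathcal E_{\mathsf p})\le\frac{z^2}w\,s^k,\qquad s:=\frac{wz^{b-1}}q<\frac1b.
\]

Suppose that $v\notin A^{\ell_0}$ is connected to $A$. Take a shortest open path from $v$ to $A$, and stop it at its first vertex at distance $\ell_0+1$ from $A$. The resulting path $\mathsf p$ satisfies $\mathcal E_{\mathsf p}$. So $m_v\le\sum_{u\in A}\Gamma(v,u)$ for all $v$, where
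\[
 \Gamma(v,u)=\one\{\dist(u,v)\le\ell_0\}+\frac{z^2}w\sum_{\mathsf p}s^{|\mathsf p|},
\]
the sum is over self-avoiding paths from $v$ to $\{u\}^{\ell_0+1}$, and $|\mathsf p|$ counts vertices. At most $\Delta b^k$ paths with $k$ vertices start, or end, at a given vertex. As $bs<1$, the row and column sums of $\Gamma$ have exponential tails.
\end{proof}

\subsection{Choosing the level}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:general}(i)}}]
Fix $\beta'\in(\beta,\beta_u)$. By Theorem~\ref{thm:criterion} it suffices to prove summability at $\beta'$. If $B^b\le q$, then by convexity $(\Delta-s)(B^s-1)\le s(B^b-1)<s(B+q-1)$ for $1\le s\le b$, and Lemma~\ref{lem:onevertex} applies. So assume that $c:=B^b/q>1$. We verify the hypotheses of Proposition~\ref{prop:paths}. Below, ``for large $q$'' means for $q$ above an absolute constant. Let $\nu=\min\{b,\log q\}$, so that $\nu\ge2$ for large $q$.

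\smallskip\noindent\emph{An upper bound on $c$.}
Evaluate~\eqref{eq:betau} at $y=(q\nu)^{1/b}$. For large $q$ we have $y^{1-b}\le(q\nu)^{-1/2}\le1/(2\nu)$, so
\[
 B-1\le(y-1)\frac{1+1/\nu}{1-1/(2\nu)}\le(y-1)\Big(1+\frac4\nu\Big).
\]
Also $b(1-1/y)\le\min\{b,\log(q\nu)\}\le2\nu$. Hence $(B/y)^b\le\exp(4b(1-1/y)/\nu)\le e^8$, that is, $c\le e^8\nu$.

\smallskip\noindent\emph{The level.}
Let $D=10^5$ and $x=(q/D)^{1/b}$, which lies in $(1,B)$ when $q>D$. We have
\[
 (B/x)^b=cD,\qquad x-1\ge\frac{\log(q/D)}b,\qquad1-\frac xB\le\frac{\log(cD)}b.
\]
So $x$ is strong provided that $\log^2(q/D)\ge cD\log^2(cD)$. This holds for large $q$, since $c\le e^8\log q$.

\smallskip\noindent\emph{The path condition.}
Put $\zeta=z/B$. For large $q$ we have $bw/B\le\min\{b,\log(cq)\}\le2\nu$, so
\[
 \frac{bw}q\,z^{b-1}=\frac{bw}B\,c\,\zeta^{b-1}\le2e^8\nu^2\zeta^{b-1}.
\]
If $x\ge D$, then $\zeta\le x^b/q+1/x\le2/D$. The right side is then at most $2e^8b^2(2/D)^{b-1}$, which is less than $1$ for every $b\ge2$. If $x<D$, then
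\[
 1-\zeta=\Big(1-\frac1x\Big)\frac{q-1}{x^b+q-1}\ge\frac{\log x}{2D},
\]
so $\zeta^{b-1}\le(q/D)^{-1/(4D)}$. The right side is then at most $2e^8(\log q)^2(q/D)^{-1/(4D)}$, which is less than $1$ for large $q$. In both cases~\eqref{eq:peierls} holds.
\end{proof}

\begin{remark}\label{rem:cubic}
Let $\Delta=3$ and $q\ge5000$. Then $e^{\beta_u}=1+2\sqrt{q-1}$, so $w\le2\sqrt q$ and $B\le2.02\sqrt q$. As above, we may assume $B^2>q$. Take $x=q^{1/3}$. Condition~\eqref{eq:strong} reads $x^2\ge B$, which holds. Also $z\le2Bq^{-1/3}$, so $2wz/q\le16.2\,q^{-1/3}<1$. The conclusion of Theorem~\ref{thm:general}(i) therefore holds for $\Delta=3$ and all $q\ge5000$.
\end{remark}

\section{Potts Glauber dynamics on \texorpdfstring{$\ZZ^d$}{Z\^{}d}}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:lattice}}}]
Fix $\beta'\in(\beta,\beta_c)$. By~\cite[Theorem~1.2]{DRT19}, there is $c>0$ such that, under the wired random-cluster measure at $\beta'$ on the ball of radius $k$ in $\ZZ^d$, the center is connected to the boundary with probability at most $e^{-ck}$.

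Let $G$ be a box or a torus, let $A$ be nonempty, and let $k=\lfloor\dist(v,A)/d\rfloor-1$. If $k\ge1$, the ball of radius $k$ around $v$ avoids $A$ and does not wrap around the torus. So it is a subgraph of the corresponding ball in $\ZZ^d$. By monotonicity in the boundary condition,
\[
 \phi^A_{\beta'}(v\conn A)\le Ce^{-c\dist(v,A)/d}\le\sum_{u\in A}Ce^{-c\dist(v,u)/d}.
\]
Balls grow polynomially, so $G$ is $M$-summable at $\beta'$ for some $M(q,d,\beta')$, and Theorem~\ref{thm:criterion} applies.

Finally, a finite subgraph of $\ZZ^d$ is obtained from a box by setting some couplings to zero and discarding isolated vertices. Restricting~\eqref{eq:lsi} to functions of the remaining spins gives~\eqref{eq:lsi} on the subgraph with the same constant. The mixing bound follows as at the end of Section~\ref{sec:criterion}.
\end{proof}

\end{document}
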